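# Noether–Lefschetz Loci and the Tate Conjecture for Hypersurfaces in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study algebraic cycles in families of smooth hypersurfaces of degree $d$ in $\mathbb P^{2n+1}$ in characteristic $p>0$. We prove the Tate conjecture for the generic member of every family of codimension at most $\varepsilon_nd^{n+1}$, where $d>(n+1)^2$ and $\varepsilon_n>0$ is an explicit constant independent of $p$. We also prove that the explicit Noether–Lefschetz theorem of Green and Voisin holds in every characteristic.

**Contents.** Introduction. Convention. 1. De Rham cohomology of a pair. 2. Supports of horizontal classes. 3. Crystalline Tate classes. 4. Noether–Lefschetz loci of small codimension. 5. Crystalline Tate classes and $\ell$-adic Tate classes.

## Introduction

Let $k$ be an algebraically closed field, and let $U$ be the space of forms of degree $d$ defining smooth hypersurfaces in $\mathbb P^{2n+1}_k$. Let $Z\subseteq U$ be an irreducible closed subvariety of codimension $c$. When $c$ is small, one expects every middle cohomology class with finite monodromy on $Z$ to come from subvarieties of small degree.

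For $k=\mathbb C$ and $n=1$, Green proved that $c\ge d-3$ if the geometric generic member has Picard number at least two [Gr1]. Green [Gr2] and Voisin [V] showed that, for $d\ge5$, equality holds only for the surfaces containing a line. Otwinowska [Ot1], [Ot2] treated all $n$. She proved the algebraicity of the classes in question when $c\le bd^n$, with $b$ fixed and $d$ sufficiently large.

In characteristic $p>0$, the case $c=0$ is due to Deligne [D1, XIX]. As far as we know, the analogues of the theorems above have remained open. The complex proofs meet two difficulties. A non-zero divisor class can have zero image in Hodge cohomology, as happens for supersingular K3 surfaces [Og1]. Also, tangent spaces do not detect inseparable dependence on parameters, so infinitesimal conditions cannot be integrated.

We prove these analogues here, for all $p$, including $p=2$ and $p\mid d$. Put
$$\varepsilon_n:=\frac{1}{(n+1)!\,\big((n+1)^2(n+2)\big)^{n+1}}.$$
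Our main result concerns a smooth hypersurface of dimension $2n$ and degree $d>(n+1)^2$ over a finitely generated field of characteristic $p$. It says that *the Tate conjecture holds if the transcendence degree of the coefficients is within $\varepsilon_nd^{n+1}$ of the maximum* (Theorem 5.2, Corollary 5.3). The crystalline version holds with $\mathbb Z_p$-coefficients (Theorem 3.7). This range is larger than that of [Ot1], [Ot2] by a factor of order $d$. It does not reach hypersurfaces over finite fields. We also prove the theorem of Green and Voisin for all $d\ge5$ (Theorem 4.1), and its higher-dimensional analogue for $d$ large in terms of $n$ alone (Theorem 4.2).

The use of the annihilator of a class, together with the theorems of Macaulay and Gotzmann, comes from [Gr2], [V], [Ot1]. The use of higher-order infinitesimal conditions appears in [Ot2], where it is combined with a global monodromy theorem. We use these conditions instead to lift the class to local cohomology with a controlled pole. The lift is unique, so for a Tate class it is fixed by the Cartier operator. This forces it to be the class of a cycle.

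The sections are arranged as follows. In Section 1, we compute the Gauss–Manin connection on forms which vanish on the hypersurface and have poles along an auxiliary divisor. In Section 2, we show that a horizontal class in the $n$-th step of the Hodge filtration is supported on a complete intersection of dimension $n$. In Section 3, we bring in Frobenius and prove the crystalline theorem. In Section 4, we deduce the results on Noether–Lefschetz loci. In Section 5, we pass to $\ell$-adic cohomology by means of overconvergence and weights.

## Convention

(1) $k$ is an algebraically closed field of characteristic $p>0$, and $n\ge1$, $d\ge2$ are integers. The affine space of forms of degree $d$ in $x_0,\dots,x_{2n+1}$ has dimension $N:=\binom{d+2n+1}{2n+1}$. It contains $U$ as an open subset.

(2) We fix an irreducible closed subvariety $Z\subseteq U$ of codimension $c$. Let $K$ be a separable closure of $k(Z)$ and $\overline K$ an algebraic closure of $K$. Put $S:=K[x_0,\dots,x_{2n+1}]$ and $P:=\operatorname{Proj}S$. Let $F\in S_d$ be the generic form of $Z$, let $X\subset P$ be its hypersurface, and put $\overline X:=X_{\overline K}$. The hyperplane class is denoted by $h$.

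(3) Derivations of $K$ act on $S$ through the coefficients. The subspace $E:=\{\xi(F)\mid \xi\in\operatorname{Der}_k(K)\}$ of $S_d$ has codimension $c$, because $K/k(Z)$ is separable. We put
$$R:=S/(E,\ F,\ \partial F/\partial x_0,\dots,\partial F/\partial x_{2n+1}),\qquad r(j):=\dim_KR_j.$$
Then $r(d)\le c$, and $R$ has finite length because $X$ is smooth.

(4) $S$ acts on linear forms $\mu\in S_e^\vee$ by $(a\mu)(g)=\mu(ag)$. Universal signs in connecting homomorphisms are suppressed.

## 1. De Rham cohomology of a pair

In this section, we first attach a linear form on $S$ to each Hodge cohomology class of the pair $(P,X)$. We then show that the forms coming from horizontal classes factor through $R$.

Put $\Omega^i_{P,X}:=\operatorname{Ker}(\Omega^i_{P/K}\to\Omega^i_{X/K})$. If $f$ is a local equation of $X$, this sheaf is $f\Omega^i_P+df\wedge\Omega_P^{i-1}$. Hence it is locally free, $\Omega^0_{P,X}=\mathcal O(-d)$, and $\Omega^\bullet_{P,X}$ is a differential graded ideal. We put
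$$H(P,X):=H^{2n+1}(P,\Omega^\bullet_{P,X}).$$
The connecting homomorphism $\partial:H^{2n}_{\rm dR}(X/K)\to H(P,X)$ has kernel $Kh^n$.

Let $\mathcal T\subset T_P$ be the sheaf of vector fields tangent to $X$. We have an exact sequence
$$0\to\mathcal T(-d)\to T_P(-d)\to\mathcal O_X\to0.\tag{1.1}$$
Choose lifts $v_\alpha$ of $1\in\mathcal O_X$ on a finite affine covering of $P$. Their differences define a class $\kappa\in H^1(P,\mathcal T(-d))$.

**Definition 1.1.** We denote the contraction with $\kappa$ by
$$\delta:H^j(P,\Omega^i_{P,X}(s))\to H^{j+1}(P,\Omega^{i-1}_{P,X}(s-d)).$$
For $\beta\in H^{2n+1-i}(P,\Omega^i_{P,X}(s))$, we put
$$\mu(\beta):=\delta^i\beta\in H^{2n+1}(P,\mathcal O(s-(i+1)d))=S_e^\vee,\qquad e=(i+1)d-s-2n-2.$$

Both $\delta$ and $\mu$ commute with multiplication by $S$.

**Lemma 1.2.** *Let $s<d$.*

1. *$H^j(P,\Omega^i_{P,X}(s))=0$ for $i+j\le 2n$.*
2. *$\mu$ is injective on $H^{2n+1-i}(P,\Omega^i_{P,X}(s))$.*
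3. *If $i\ge1$, then $\mu(\beta)$ is killed by $F$ and by its partial derivatives.*

*Proof.* For $i\ge1$ we have exact sequences
$$0\to\Omega_P^i(-d)\to\Omega^i_{P,X}\to\Omega_X^{i-1}(-d)\to0,$$
$$0\to\Omega^{i-1}_{P,X}(-d)\to\Omega_P^{i-1}(-d)\to\Omega_X^{i-1}(-d)\to0.$$
The first surjection is $\omega\mapsto(\iota_{v_\alpha}\omega)|_X$. Thus $\delta$ is this surjection followed by the connecting map of the second sequence.

By Bott's formula, $H^j(P,\Omega_P^a(s-d))=0$ for all $a$ and all $j\le2n$. So $\delta$ is injective for $j\le 2n$. Iterating, we embed $H^j(P,\Omega^i_{P,X}(s))$ in $H^{i+j}(P,\mathcal O(s-(i+1)d))$ whenever $i+j\le2n+1$. This gives (1) and (2).

The form $F$ vanishes on $X$, and $(\partial F/\partial x_j)|_X$ is the image of $\partial/\partial x_j\in H^0(P,T_P(-1))$. By (1.1), these forms kill $\kappa$. This gives (3). ∎

Next we allow poles.

**Definition 1.3.** For an effective divisor $D$ on $P$, possibly zero, and for $m=1,2$, we define a complex of rational forms by
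$$A_m(D)^i:=\Omega^i_{P,X}\big(\max(0,i-n+m)D\big).$$

Assume that $(n+2)\deg D<d$. By Lemma 1.2(1), the map
$$H^{2n+1}(P,A_m(D)^{\ge i})\to H^{2n+1}(P,A_m(D)^\bullet)$$
is injective. We denote its image by $\mathrm{Fil}^i$. A class in $\mathrm{Fil}^i$ has an image in $H^{2n+1-i}(P,A_m(D)^i)$, which we call its *symbol*. The symbol vanishes exactly when the class lies in $\mathrm{Fil}^{i+1}$. For $D=0$ this defines a filtration on $H(P,X)$.

We recall the Čech description of the Gauss–Manin connection [KO]. Let $\xi\in\operatorname{Der}_k(K)$ and $G=\xi(F)$. The derivations $\theta_\alpha:=\xi-Gv_\alpha$ extend $\xi$ and preserve the ideal of $X$. The formula
$$(\nabla_\xi\omega)_{\alpha_0\cdots\alpha_q}=L_{\theta_{\alpha_0}}\omega_{\alpha_0\cdots\alpha_q}\pm\iota_{\theta_{\alpha_0}-\theta_{\alpha_1}}\omega_{\alpha_1\cdots\alpha_q}\tag{1.2}$$
defines a chain map on the Čech–de Rham complex of rational forms, by Cartan's identity. It preserves the subcomplexes given by $\Omega_P^\bullet$ and $\Omega^\bullet_{P,X}$, and it induces the Gauss–Manin connection on $H_{\rm dR}^{2n}(X/K)$. A class is *horizontal* if it is killed by every $\nabla_\xi$. The map $\partial$ preserves horizontality.

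**Proposition 1.4.** *Let $\lambda\in H(P,X)$ be horizontal, and assume that $(n+2)\deg D<d$. Suppose that the image $\lambda_D$ of $\lambda$ in $H^{2n+1}(P,A_1(D)^\bullet)$ lies in $\mathrm{Fil}^i$, with $i\ge1$ and with symbol $\beta$. Then $\mu(\beta)$ factors through $R$.*

*Proof.* The Lie derivative in (1.2) preserves the degree of a form. It preserves regular forms, and it raises the order of a pole along $D$ by at most one. The contraction lowers the degree by one and does not raise the order of the pole. So (1.2) maps the Čech complex of $A_1(D)^\bullet$ to that of $A_2(D)^\bullet$, and it maps $\mathrm{Fil}^i$ to $\mathrm{Fil}^{i-1}$.

Only the contraction contributes to the symbol of $\nabla_\xi\lambda_D$. This symbol is therefore $\pm G\,\delta\beta$. On the other hand, $\nabla_\xi\lambda_D$ is the image of $\nabla_\xi\lambda=0$. Hence $G\,\delta\beta=0$, and so $G\mu(\beta)=0$, for every $G\in E$. We conclude by Lemma 1.2(3). ∎

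**Remark 1.5.** The derivation $\xi$ need not preserve $D$. So $D$ may vary with the point of $Z$ at no cost in codimension. This allows us to take $\deg D$ proportional to $d$.

## 2. Supports of horizontal classes

In this section, we first estimate the Hilbert function of $R$. We then use the estimates to lift horizontal classes to local cohomology.

We recall two theorems valid over any field [BH, §§4.2–4.3]. Macaulay's theorem says that $r(j+1)\le r(j)^{\langle j\rangle}$. The function $x\mapsto x^{\langle j\rangle}$ is increasing and independent of the number of variables, and $x^{\langle j\rangle}=x$ for $x\le j$. The bound is attained by a lexsegment ideal generated in degrees at most $j$. Gotzmann's theorem says that, if an ideal is generated in degrees at most $j$ and the bound is attained at $j$, then it is attained in all larger degrees.

**Lemma 2.1.**

1. *If $c\le\binom{d+n+1}{n+1}$, then $r(j)\le c\,(j/d)^{n+1}$ for $j\ge d$.*
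2. *If $c\le d$, then $r(d+i)\le\max(0,c-i)$ for $i\ge0$.*

*Proof.* (1) In a polynomial ring in $n+2$ variables $y_a$, take the ideal generated by the lexsegment of codimension $c$ in degree $d$. Let $r'$ be the Hilbert function of the quotient. Macaulay's theorem gives $r(j)\le r'(j)$ for $j\ge d$.

Count the pairs $(u,y_a)$, where $u$ is a monomial of degree $j+1$ outside the ideal, with weight equal to the exponent of $y_a$ in $u$. If the weight is positive, then $u/y_a$ is also outside the ideal. We obtain
$$(j+1)\,r'(j+1)\le(j+n+2)\,r'(j).$$
Since $(j+n+2)/(j+1)\le(1+1/j)^{n+1}$, the assertion follows.

(2) Suppose that $j\ge d$ and $0<r(j)\le j$. Then $r(j+1)\le r(j)$. Equality would make $r$ constant from $j$ on, by Gotzmann's theorem. This is impossible, as $R$ has finite length. ∎

**Definition 2.2.** An integer $t\ge1$ is *admissible* if the following conditions hold.

- (a) $(n+1)^2t<d$.
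- (b) $R_{e_1}=0$, where $e_1:=(n+2)d-2t-2n-2$.
- (c) Every linear form on $R_{e_0}$, where $e_0:=(n+1)(d-2)$, is killed by a regular sequence $a_0,\dots,a_n\in S_t$.

**Proposition 2.3.** *An integer $t\ge 1$ satisfying* (a) *is admissible in each of the following cases.*

1. *$(n+2)^{n+1}c<\binom{t+n+1}{n+1}$.*
2. *$n=t=1$ and $c\le d-3$.*

*In particular, an admissible integer exists if $d>(n+1)^2$ and $c\le\varepsilon_nd^{n+1}$.*

*Proof.* (1) Let $e$ be $e_0$ or $e_1$, and let $\mu\in R_e^\vee$. Condition (a) implies $d\le e-t\le(n+2)d$. By Lemma 2.1(1), the space $I_t:=\{a\in S_t\mid a\mu=0\}$ has codimension at most
$$r(e-t)\le(n+2)^{n+1}c<\binom{t+n+1}{n+1}.$$
A variety of dimension $n+1$ imposes at least $\binom{t+n+1}{n+1}$ conditions on forms of degree $t$. So the base locus of $I_t$ has dimension at most $n$. As $K$ is infinite, $I_t$ contains a regular sequence of length $n+1$. This proves (c).

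Now suppose that $e=e_1$ and $\mu\neq0$. The forms of degree $d$ which kill $\mu$ have no common zero. So we can complete our regular sequence by $n+1$ such forms. The resulting complete intersection ring vanishes in degrees above $(n+1)(t+d-2)$. Thus $e_1\le(n+1)(t+d-2)$, that is, $d\le(n+3)t$. This contradicts (a), and (b) follows.

(2) Here $d\ge5$. Lemma 2.1(2) gives $R_{3d-6}=0$ and $r(2d-5)\le2$. The first statement is (b). By the second, every linear form on $R_{2d-4}$ is killed by two independent elements of $S_1$.

For the last assertion, take $t=\lfloor(d-1)/(n+1)^2\rfloor$. Then $t+1\ge d/(n+1)^2$ and $\binom{t+n+1}{n+1}>(t+1)^{n+1}/(n+1)!$. So (1) applies. ∎

Let $a_0,\dots,a_n\in S_t$ be a regular sequence, with divisors $D_j$ and common zero scheme $\Gamma$. For a vector bundle, $H^q_\Gamma$ vanishes when $q\le n$. Hence
$$H^{2n+1}_\Gamma(P,\Omega^{\ge n}_{P,X})=\{\eta\in H^{n+1}_\Gamma(P,\Omega^n_{P,X})\mid d\eta=0\}.$$
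Such an $\eta$ therefore has a class in $\mathrm{Fil}^nH(P,X)$. We put
$$\mathcal N(s):=\{\eta\in H^{n+1}_\Gamma(P,\Omega^n_{P,X}(s))\mid a_0\eta=\dots=a_n\eta=0\}.$$

**Lemma 2.4.** *Assume that $(n+1)^2t<d$.*

1. *If $s+(n+1)t<d$, then $\mathcal N(s)\to H^{n+1}(P,\Omega^n_{P,X}(s))$ is injective.*
2. *If $\lambda\in\mathrm{Fil}^nH(P,X)$ satisfies $\lambda_{D_j}=0$ for all $j$, then $\lambda$ is the class of some $\eta\in\mathcal N(0)$ with $d\eta=0$.*

*Proof.* For $J\subseteq\{0,\dots,n\}$, put $D_J=\sum_{j\in J}D_j$. For $i\ge n$, consider the complex
$$\Omega^i_{P,X}\to\bigoplus_{|J|=1}A_1(D_J)^i\to\cdots\to\bigoplus_{|J|=n+1}A_1(D_J)^i.\tag{2.1}$$
It is the Koszul complex of the regular sequence $(a_j^{\,i-n+1})_j$, and it is a subcomplex of the Čech complex computing local cohomology along $\Gamma$. Its only cohomology sheaf $Q^i$ is in degree $n+1$. This $Q^i$ is the subsheaf of $\mathcal H^{n+1}_\Gamma(\Omega^i_{P,X})$ killed by all $a_j^{\,i-n+1}$. In particular, $H^0(P,Q^n(s))=\mathcal N(s)$.

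(1) Take $i=n$ and twist (2.1) by $s$. By Lemma 1.2(1), its terms have no cohomology in degrees at most $n$. So $H^0(P,Q^n(s))$ injects into $H^{n+1}$ of the first term.

(2) The complexes (2.1) are compatible with exterior differentiation. They give a spectral sequence
$$E_1^{a,q}=\bigoplus_{|J|=a}H^q(P,A_1(D_J)^{\ge n})\ \Longrightarrow\ H^{a+q-n-1}(P,Q^\bullet).$$
For $i\le2n$, the twist occurring in $A_1(D_J)^i$ is at most $(n+1)^2t<d$. So $E_1^{a,q}=0$ for $q\le2n$, by Lemma 1.2(1). It follows that
$$\operatorname{Ker}(E_1^{0,2n+1}\to E_1^{1,2n+1})=H^n(P,Q^\bullet)=\{\eta\in\mathcal N(0)\mid d\eta=0\}.$$
By assumption, $\lambda$ belongs to the left-hand side. ∎

**Theorem 2.5.** *Let $t$ be admissible.*

1. *$\mathrm{Fil}^{n+1}H(P,X)$ contains no non-zero horizontal class.*
2. *Let $\lambda\in\mathrm{Fil}^nH(P,X)$ be horizontal. Then, for some regular sequence $a_0,\dots,a_n\in S_t$, it is the class of an element $\eta\in\mathcal N(0)$ with $d\eta=0$.*

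*Proof.* We first prove the following claim: if $\lambda$ is horizontal, $\deg D\le t$ and $\lambda_D\in\mathrm{Fil}^{n+1}$, then $\lambda_D=0$.

Suppose that $\lambda_D\in\mathrm{Fil}^i$ with $n+1\le i\le2n+1$, and let $\beta$ be its symbol. By Proposition 1.4, $\mu(\beta)$ is a linear form on $R_e$, where
$$e=(i+1)d-(i-n+1)\deg D-2n-2\ \ge\ e_1.$$
So $\mu(\beta)=0$ by (b). The twist $(i-n+1)\deg D$ is at most $(n+2)t<d$, so $\beta=0$ by Lemma 1.2(2). Induction on $i$ proves the claim. The case $D=0$ is (1).

For (2), let $\beta$ be the symbol of $\lambda$. By Proposition 1.4, $\mu(\beta)\in R_{e_0}^\vee$. Choose $a_0,\dots,a_n$ as in (c). Then $a_j\beta=0$ by Lemma 1.2(2). But $a_j\beta$ is the symbol of $\lambda_{D_j}$. So $\lambda_{D_j}\in\mathrm{Fil}^{n+1}$, and $\lambda_{D_j}=0$ by the claim. Now apply Lemma 2.4(2). ∎

## 3. Crystalline Tate classes

In this section, we first define the Tate classes of the family and study their reduction modulo $p$. We then prove that they are algebraic.

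The Hodge cohomology of a family of smooth hypersurfaces is locally free and commutes with base change, and its Hodge–de Rham spectral sequence degenerates [D1, XI]. Hence the $2n$-th relative crystalline cohomology of the universal family is a locally free $F$-crystal $\mathcal E$ on $U$, compatible with base change. Put $H:=H^{2n}_{\rm crys}(\overline X/W(\overline K))$, and let $\varphi$ be its Frobenius. We write $\bar z$ for the image of $z\in H$ in $H/pH=H^{2n}_{\rm dR}(\overline X/\overline K)$.

An $n$-dimensional subvariety $V\subset\overline X$ has a class $[V]\in H$ with $\varphi[V]=p^n[V]$. Its reduction lies in $\mathrm{Fil}^n$, and its symbol is the image of the fundamental class $\mathrm{cl}(V)\in H^n_V(\overline X,\Omega^n)$. At the generic point of $V$, the latter is $dz_1\cdots dz_n/(z_1\cdots z_n)$, where the $z_j$ are regular parameters. For these facts, see [Gro].

**Definition 3.1.** Let $T$ run through the connected affine schemes étale over the smooth locus of $Z$, with $k(Z)\subseteq k(T)\subset K$. Let $M(T)$ be the module of global sections of the crystal $\mathcal E|_T$. We denote by $\Theta$ the set of $z\in H$ which come from some $M(T)$ and satisfy $\varphi z=p^nz$.

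By the Dieudonné–Manin classification, $\Theta$ is a free $\mathbb Z_p$-module of finite rank.

**Lemma 3.2.**

1. *$M(T)$ is a finite free $W(k)$-module stable under $\varphi$. The map $M(T)/p\to H/p$ is injective, and its image consists of horizontal classes in $H^{2n}_{\rm dR}(X/K)$.*
2. *For every $n$-dimensional subvariety $V\subset\overline X$, we have $[V]\in\Theta$.*

*Proof.* (1) On a smooth formal lift of $T$, the module $M(T)$ is the kernel of the connection on a finite projective module. So it is saturated in that module, $p$-adically separated, and of finite rank over $W(k)$. Modulo $p$, the module with connection is $H^{2n}_{\rm dR}(X_T/T)$, which injects into $H/p$.

(2) For suitable $T$ and $a$, the subvariety $V$ spreads out over $T'=T^{1/p^a}$. Its class gives a section $z'$ of $\mathcal E|_{T'}$. The $a$-th power of the absolute Frobenius of $T'$ factors as $T'\to T\xrightarrow{g}T'$, and $g^*z'$ is a section of the $a$-th Frobenius pull-back of $\mathcal E|_T$. Applying the Frobenius structure, we find that $\varphi^a[V]=p^{an}[V]$ lies in $M(T)$. By (1), $H/M(T)$ has no $p$-torsion. Hence $[V]\in M(T)$. ∎

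The proof of (2) is a form of the topological invariance of convergent isocrystals; see [Og2] and [Sh, Proposition 3.1].

Let $\mathrm{Con}_i=H^{2n}(\overline X,\tau_{\le i}\Omega^\bullet)$ be the conjugate filtration, and let $C$ be the Cartier operator. We need the following theorem of Mazur and Ogus.

**Theorem 3.3** ([BO, Theorem 8.26]). *Let $z\in H$ satisfy $\varphi z\in p^iH$. Then $\bar z\in\mathrm{Fil}^i$, and the reduction of $p^{-i}\varphi z$ lies in $\mathrm{Con}_i$. The operator $C$ sends the image of this reduction in $H^{2n-i}(\overline X,\mathcal H^i(\Omega^\bullet))$ to the symbol of $\bar z$.*

For $z\in\Theta$, put $\lambda(z):=\partial\bar z$. By Lemma 3.2 and Theorem 3.3, it is a horizontal class in $\mathrm{Fil}^nH(P,X)$. Note also that the symbol of $h^n$ is non-zero, since $H^n(P,\Omega^n_{P,X})=0$.

**Lemma 3.4.** *If $z\in\Theta$ and $\lambda(z)=0$, then $z\in p\Theta+\mathbb Z_ph^n$.*

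*Proof.* We have $\bar z=uh^n$ with $u\in K$. Theorem 3.3, applied to $z$ and to $h^n$, gives $u^{1/p}=u$. Lift $u$ to $\tilde u\in\mathbb Z$.Then $z-\tilde uh^n\in pH\cap\Theta$, and $pH\cap\Theta=p\Theta$ by Lemma 3.2(1). ∎

The next lemma is a case of purity for logarithmic forms [Gro]. We include a direct proof. We write $Z\Omega^n$ for the sheaf of closed forms.

**Lemma 3.5.** *Let $y$ be a point of codimension $m\ge n$ on a smooth $\overline K$-variety, with regular parameters $z_1,\dots,z_m$. Let $\omega\in H^m_y(Z\Omega^n)$ satisfy $C\omega=\omega$ in $H^m_y(\Omega^n)$. If $m>n$, then $\omega=0$. If $m=n$, then $\omega$ is an $\mathbb F_p$-multiple of $dz_1\cdots dz_n/(z_1\cdots z_n)$.*

*Proof.* The quotient $\Omega^n/Z\Omega^n$ is locally free via Frobenius, so $H^m_y(Z\Omega^n)\subseteq H^m_y(\Omega^n)$. These groups and the operator $C$ depend only on the completed local ring $L[[z_1,\dots,z_m]]$, where $L$ is the residue field. So we may compute on $L[z_1,\dots,z_m]$.

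Give $z_j$ and $dz_j$ the $j$-th basis vector of $\mathbb Z^m$ as degree. Then $C$ sends degree $\alpha$ to degree $\alpha/p$, and it kills the degrees not divisible by $p$. Considering a component of $\omega$ with $|\alpha|$ maximal, we see that $\omega$ has degree zero.

The degree zero part of $H^m_y(\Omega^n)$ is $\Omega_L^{n-m}\cdot dz_1\cdots dz_m/(z_1\cdots z_m)$. It vanishes for $m>n$. For $m=n$, closedness says that the coefficient of $\omega$ is a $p$-th power $w^p$. Then $C\omega=\omega$ says that $w=w^p$. ∎

**Proposition 3.6.** *Let $t$ be admissible and $z\in\Theta$. Let $\Gamma$ and $\eta$ be attached to $\lambda(z)$ by Theorem 2.5(2). Then, over $\overline K$,*
$$\eta=\sum_Vu_V\,\partial\,\mathrm{cl}(V),\qquad u_V\in\mathbb F_p,$$
*where $V$ runs through the irreducible components of $\Gamma_{\overline K}$ contained in $\overline X$.*

*Proof.* We work over $\overline K$. The Cartier isomorphisms for $P$ and $X$ show that $\mathcal H^i(\Omega^\bullet_P)\to\mathcal H^i(\Omega^\bullet_X)$ is surjective. So $C$ identifies $\mathcal H^i(\Omega^\bullet_{P,X})$ with $\Omega^i_{P,X}$. For the same reason, the sequence
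$$0\to\Omega^\bullet_{P,X}\to\Omega^\bullet_P\to\Omega^\bullet_X\to0$$
stays exact on closed forms and after applying $\tau_{\le n}$.

Via Frobenius, $\Omega^\bullet_{P,X}$ is a bounded complex of vector bundles with locally free cohomology. Its cycles and boundaries are therefore subbundles. Since $d\eta=0$, it follows that $\eta\in H^{n+1}_\Gamma(P,Z\Omega^n_{P,X})$. So $C\eta$ is defined.

We claim that $C\eta=\eta$. First, $a_jC\eta=C(a_j^p\eta)=0$, so both elements belong to $\mathcal N(0)$. Next, Lemma 1.2(1) and the Cartier isomorphism give $H^{2n}(P,\tau_{>n}\Omega^\bullet_{P,X})=0$. Hence $\lambda(z)$ has at most one lift to $H^{2n+1}(P,\tau_{\le n}\Omega^\bullet_{P,X})$.

The element $\eta$ gives one such lift, and the boundary of $\bar z\in\mathrm{Con}_n$ gives another. They agree, so Theorem 3.3 shows that the image of $C\eta$ in $H^{n+1}(P,\Omega^n_{P,X})$ is the symbol of $\lambda(z)$. This symbol is also the image of $\eta$. The claim now follows from Lemma 2.4(1).

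Consider the exact sequence
$$0\to H^n_{\Gamma\cap X}(X,\Omega^n_X)\xrightarrow{\partial}H^{n+1}_\Gamma(P,\Omega^n_{P,X})\to H^{n+1}_\Gamma(P,\Omega^n_P)\tag{3.1}$$
and its analogue for closed forms. By depth, an element of the last group is determined at the generic points of $\Gamma$. These have codimension $n+1$ in $P$, so the image of $\eta$ is zero by Lemma 3.5.

Thus $\eta=\partial\eta'$, where $\eta'$ is closed and $C\eta'=\eta'$. Again by depth, $\eta'$ is determined at the points of $\Gamma\cap X$ of codimension $n$ in $X$. Lemma 3.5 shows that $\eta'=\sum u_V\mathrm{cl}(V)$ with $u_V\in\mathbb F_p$. ∎

We can now prove the crystalline form of our main result.

**Theorem 3.7.** *Let $t$ be admissible; such a $t$ exists if $d>(n+1)^2$ and $c\le\varepsilon_nd^{n+1}$.*

1. *For every $T$, all slopes of $M(T)[1/p]$ are at most $n$.*
2. *The $\mathbb Z_p$-module $\Theta$ is generated by $h^n$ and classes $[V]$, where each $V\subset\overline X$ is an irreducible component of a complete intersection of $n+1$ hypersurfaces of degree $t$.*

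*Proof.* (1) Let $z\in M(T)$ satisfy $\varphi z\in p^{n+1}M(T)$. Then $\bar z$ is horizontal and lies in $\mathrm{Fil}^{n+1}$. By Theorem 2.5(1), $\bar z\in Kh^n\cap\mathrm{Fil}^{n+1}=0$. So $z\in pM(T)$. Hence all elementary divisors of $\varphi$ on $M(T)$ divide $p^n$. Thus $p^n\varphi^{-1}$ preserves $M(T)$, which proves (1).

(2) Let $z\in\Theta$. Lift the $u_V$ of Proposition 3.6 to integers $\tilde u_V$, and put $z':=z-\sum\tilde u_V[V]$. By Lemma 3.2(2), $z'\in\Theta$. The symbol of $\lambda(z')$ vanishes, so $\lambda(z')=0$ by Theorem 2.5(1). By Lemma 3.4, $z'\in p\Theta+\mathbb Z_ph^n$. Nakayama's lemma completes the proof. ∎

## 4. Noether–Lefschetz loci of small codimension

In this section, we determine the largest family carrying an extra cycle, first for surfaces and then in all even dimensions.

The forms in $U$ which vanish on some linear $\mathbb P^n$ constitute an irreducible closed subset $Z_{\rm lin}$. Counting parameters gives
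$$\operatorname{codim}Z_{\rm lin}\ge\binom{d+n}{n}-(n+1)^2.\tag{4.1}$$

**Theorem 4.1.** *Let $n=1$ and $d\ge5$. Suppose that $\overline X$ has Picard number at least two. Then $c\ge d-3$. If $c=d-3$, then $Z$ is the locus of surfaces containing a line.*

*Proof.* Suppose that $c\le d-3$. By Proposition 2.3(2), $t=1$ is admissible. So $\Theta$ is generated by $h$ and classes of lines.

By Lemma 3.2(2) and the non-degeneracy of the intersection form on $\mathrm{NS}(\overline X)_{\mathbb Q}$, the rank of $\Theta$ is at least two. So $\overline X$ contains a line, and $Z\subseteq Z_{\rm lin}$. By (4.1), $c=d-3$ and $Z=Z_{\rm lin}$. ∎

For $d=4$, the bound $c\ge d-3$ is Deligne's theorem [D1, XIX].

**Theorem 4.2.** *For $n\ge1$ and a real number $b\ge1$, there is an integer $d_0(n,b)$, independent of $p$, with the following property. If $d\ge d_0(n,b)$ and $c\le bd^n/n!$, then $\Theta$ is generated by $h^n$ and classes of subvarieties of degree at most $b$.*

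*In particular, if $d$ is large in terms of $n$ and $\Theta\ne\mathbb Z_ph^n$, then*
$$c\ge\binom{d+n}{n}-(n+1)^2,$$
*and equality implies $Z=Z_{\rm lin}$.*

*Proof.* For large $d$, the integer $t=\lfloor d/(2(n+1)^2)\rfloor$ is admissible by Proposition 2.3(1). Take $z\in\Theta$, and take a component $V$ with $u_V\ne0$ in Proposition 3.6. By the proof of Theorem 3.7(2), it suffices to show that $g:=\deg V$ is at most $b$.

Let $h_V$ be the Hilbert function of $V$. A birational projection of $V$ onto a hypersurface in $\mathbb P^{n+1}$ gives
$$h_V(j)\ge\sum_{i=0}^{\min(g-1,j)}\binom{j-i+n}{n}.\tag{4.2}$$

Put $j=\lfloor d/2\rfloor$, and let $\beta$ be the symbol of $\lambda(z)$. Suppose that a form $a$ of degree $j$ kills $\mu(\beta)$. Then $a\beta=0$ by Lemma 1.2(2), and $a\eta=0$ by Lemma 2.4(1). By (3.1) and the local expression of $\mathrm{cl}(V)$, the form $a$ vanishes on $V$. Therefore, by Lemma 2.1(1),
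$$h_V(j)\le r(e_0-j)\le(n+2)^{n+1}bd^n/n!.$$
Comparing with (4.2), we find that $g$ is bounded in terms of $n$ and $b$ once $d$ is large.

The Chow form of $V$ therefore has a bounded number $B$ of coefficients. Containing a given $V$ imposes $h_V(d)$ conditions on $F$. Hence
$$c\ge h_V(d)-B\ge gd^n/n!-O_{n,b}(d^{n-1}).$$
For large $d$ this forces $g\le b$. For the last assertion, take $b=3/2$ and use (4.1). ∎

## 5. Crystalline Tate classes and $\ell$-adic Tate classes

In this section, we first recall some facts on overconvergent $F$-isocrystals. We then transfer Theorem 3.7 to $\ell$-adic cohomology. We take $k=\overline{\mathbb F}_p$ and fix a prime $\ell\ne p$.

The universal hypersurface and its natural compactification lift to $\mathbb Z_p$. So its relative de Rham cohomology, with the cup product, defines an overconvergent $F$-isocrystal $\mathcal E^\dagger$ on $U_{\mathbb F_p}$ ([B, Théorème 5], [Ts, 4.1.4]). The associated crystalline $F$-isocrystal is $\mathcal E[1/p]$, by the comparison of relative convergent and crystalline cohomology [Sh, Theorem 2.36]. Let $\mathcal E_\ell$ be the lisse sheaf given by $H^{2n}(-,\mathbb Q_\ell)$ of the fibres.

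Let $T_0$ be a smooth geometrically connected variety of dimension $m$ over $\mathbb F_q$, with a morphism to $U_{\mathbb F_p}$. We use the following facts on $T_0$; $\ell$-adic cohomology is taken over $k$.

- (i) At each closed point, $\mathcal E_\ell$ and $\mathcal E^\dagger$ have the same Frobenius polynomial. It has rational coefficients and is pure of weight $2n$ [KM].
- (ii) Both theories satisfy the trace formula and Poincaré duality, and $H^i_c$ has weights at most $2n+i$ ([D2], [ES], [Ke1], [Ke2]).
- (iii) Being pure, $\mathcal E^\dagger$ is semisimple as an overconvergent isocrystal [AC, Theorem 4.3.1].

**Lemma 5.1.** *Put $M^\dagger:=H^0_{\rm rig}(T_0,\mathcal E^\dagger)$. Then $\dim M^\dagger=\dim H^0(T_{0,k},\mathcal E_\ell)$. The slopes of $M^\dagger$ are symmetric about $n$, and the cup product on $M^\dagger$ is non-degenerate.*

*Proof.* By (i), the two $L$-functions are the same element of $\mathbb Q(u)$. In either theory, duality and the cup product give $H_c^{2m}\cong(H^0)^\vee(-2n-m)$. This space is pure of weight $2n+2m$. By (ii), its eigenvalues are exactly the reciprocal poles of that weight.

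So Frobenius has the same eigenvalues on the two spaces $H^0$, and they form a Galois-stable multiset of Weil numbers of weight $2n$. This multiset is stable under $\alpha\mapsto q^{2n}/\alpha$, which proves the symmetry of the slopes.

By (iii), $\mathcal E^\dagger$ is the direct sum of its constant part and an isocrystal with no constant constituent. The two summands are orthogonal. This proves the last assertion. ∎

**Theorem 5.2.** *Assume that $d>(n+1)^2$ and $c\le\varepsilon_nd^{n+1}$. Then every class in $H^{2n}(\overline X,\mathbb Q_\ell(n))$ fixed by an open subgroup of $\operatorname{Gal}(K/k(Z))$ is a $\mathbb Q_\ell$-linear combination of classes of algebraic cycles.*

*Proof.* Let $H_\ell^{\rm fix}$ be the space of such classes, and let $\rho$ be its dimension. It contains all algebraic classes. Choose $T$ as in Definition 3.1 with $H_\ell^{\rm fix}=H^0(T,\mathcal E_\ell(n))$, and descend $T\to U$ to a model $T_0$ over a finite field.

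Put $M':=M^\dagger\otimes_{W(\mathbb F_q)}W(k)$. It is a $\varphi$-stable subspace of $M(T)[1/p]$, of dimension $\rho$ by Lemma 5.1. Its slopes are at most $n$ by Theorem 3.7(1), and they are symmetric about $n$. So they all equal $n$. Hence $M'$ is spanned by elements of $\Theta$.

By Theorem 3.7(2), $M'$ lies in the span of finitely many cycle classes. The cup product is non-degenerate on $M'$, so the intersection matrix of these cycles has rank at least $\rho$. Intersection numbers are the same in both cohomology theories. So the $\ell$-adic classes of these cycles span a subspace of $H_\ell^{\rm fix}$ of dimension at least $\rho$, which is the whole space. ∎

**Corollary 5.3.** *Let $L$ be a finitely generated field of characteristic $p$. Let $Y\subset\mathbb P_L^{2n+1}$ be a smooth hypersurface of degree $d>(n+1)^2$. Suppose that the coefficients of an equation of $Y$ generate a field of transcendence degree at least $N-\varepsilon_nd^{n+1}$ over $\mathbb F_p$. Then, for all $i$ and all $\ell\ne p$, the cycle map*
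$$\mathrm{CH}^i(Y)\otimes\mathbb Q_\ell\longrightarrow H^{2i}(Y_{\overline L},\mathbb Q_\ell(i))^{\operatorname{Gal}(L^{\rm sep}/L)}$$
*is surjective.*

*Proof.* For $i\ne n$, the cohomology is spanned by $h^i$. For $i=n$, let $Z$ be the closure in $U_k$ of the $\overline L$-point given by the equation. Then $c\le\varepsilon_nd^{n+1}$.

The compositum $kL$ is finitely generated over $k(Z)$. So its absolute Galois group has open image in $\operatorname{Gal}(K/k(Z))$. By Theorem 5.2, an invariant class is a combination of cycles defined over a finite extension $L'/L$. Pushing forward to $Y$ and dividing by $[L':L]$ gives the assertion. ∎

**Remark 5.4.** Sections 1 and 2 do not use the characteristic, and they give the same range over $\mathbb C$. Indeed, by the theorem of the fixed part, the classes with finite monodromy on $Z$ form a Hodge structure consisting of horizontal algebraic de Rham classes. It has type $(n,n)$ by Theorem 2.5(1). By Theorem 2.5(2) and the vanishing of $H^{2n+1}_{\Gamma,\rm dR}(P)$, it is spanned by $h^n$ and classes supported in dimension at most $n$. Such classes are algebraic.
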